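\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\CC{\mathbb C}\def\HH{\mathbb H}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\mc{\mathcal}\def\vol{\mathrm{vol}}\def\Stab{\mathrm{Stab}}
\def\Oin{\Omega^{\mathrm{in}}}\def\Oout{\Omega^{\mathrm{out}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{A converse to the Masur--Veech theorem\\ in Donaldson--Thomas theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A connected component of the space of stability data, of rank at least $12$ and with positive refined Donaldson--Thomas invariants, is shown to have topologically transitive Teichm\"uller flow if and only if its invariants count finite-length geodesics of quadratic differentials with simple zeros and simple poles.
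No surface or quiver is assumed: the surface is reconstructed from the wall-crossing formula.
As a consequence, a 3-d Calabi--Yau category with these properties has the same invariants as one of Haiden's categories $\mc C_{g,n}$ and, up to covering, the same component of stability conditions.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Teichm\"uller flow and wall-crossing}

Moduli spaces of quadratic differentials were realized as spaces of stability conditions by Bridgeland--Smith~\cite{bs} and Haiden--Katzarkov--Kontsevich~\cite{hkk}.
Let $\mc Q_{g,n}$ be the space of marked quadratic differentials of genus $g$ with simple zeros and $n$ simple poles.
Haiden~\cite{h1} identified it with a component of the space of stability conditions of a 3-d Calabi--Yau (3CY) category $\mc C_{g,n}$, whose refined Donaldson--Thomas (DT) invariants at a generic point are
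\begin{equation}\label{count}
\Omega(\gamma)=N_{++}(\gamma)+2N_{+-}(\gamma)+4N_{--}(\gamma)+(y+y^{-1})N_c(\gamma),\qquad y=q^{1/2}.
\end{equation}
Here $N_c$ counts flat cylinders, and the other terms count saddle connections between distinct zeros ($+$) and poles ($-$).

By the theorem of Masur and Veech~\cite{masur,veech}, the Teichm\"uller flow on $\mc Q_{g,n}$ is ergodic modulo scaling and the mapping class group.
This flow is defined on every space of stability conditions, and one would like to know where else it has such dynamics.
Questions of this kind motivate~\cite{h2}.
In~\cite[Section 1.2]{h1} Haiden suggests that dense orbits are exceptional, and that together with wall-crossing they should restrict the DT invariants severely.
We prove that transitivity of the Teichm\"uller flow forces them to be~\eqref{count}.

The statement uses only the numerical framework of Kontsevich--Soibelman~\cite{ks}.
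Let $\Gamma$ be a lattice of rank $d$ with a non-degenerate skew-symmetric pairing.
A point of the space $\Stab(\Gamma)$ of \emph{stability data} consists of a central charge $Z:\Gamma\to\CC$ and a collection of refined invariants with the support property.
The topology expresses the wall-crossing formula.
The Teichm\"uller flow $g_t$ replaces $Z$ by $e^t\,\mathrm{Re}\,Z+ie^{-t}\,\mathrm{Im}\,Z$.

\begin{df}
Let $\Sigma$ be a connected component of $\Stab(\Gamma)$, and let $G$ be the group of isometries of $\Gamma_\QQ$ which preserve it.
\begin{enumerate}
\item $\Sigma$ is \textbf{positive} if at generic points every $\Omega(\gamma)$ is the character of a finite-dimensional representation of $SU(2)$, possibly zero.
\item $\Sigma$ is \textbf{transitive} if for any non-empty open $U,U'\subset\Sigma$ there are arbitrarily large $t$ for which $g_tU$ meets $\RR_{>0}\cdot G\cdot U'$.
\end{enumerate}
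\end{df}

Positivity is the property conjectured for BPS spectra of $\mc N=2$ field theories by Gaiotto--Moore--Neitzke~\cite{gmn}.
Transitivity holds whenever the flow on $\Sigma/(\RR_{>0}\times G)$ has an ergodic invariant probability measure of full support.
The invariants~\eqref{count} define a positive transitive component, which we denote by $\Sigma_{g,n}$.
Our first main result is the converse (Theorem~\ref{main} in the main text).

\begin{theorem}\label{intro1}
Let $\Sigma\subset\Stab(\Gamma)$ be a positive transitive component, with $d\geq12$.
Then there are $g,n\geq0$ with $6g-6+2n=d$ and a rational isometry of charge lattices which identifies $\Sigma$ with $\Sigma_{g,n}$.
\end{theorem}

Some bound on the rank is necessary.
For $d=2$ any $SL(2,\ZZ)$-invariant choice of characters $\Omega(\gamma)$, not all zero, gives a transitive component.
We do not settle the ranks $4,6,8,10$, where exceptional quivers interfere with the proof.

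\subsubsection{Construction of the surface.}
Transitivity is used only to show that $\Sigma$ is \emph{tame} and \emph{complete}.
The first means that walls are modeled on Dynkin or Euclidean quivers.
The second means, roughly, that for generic $\mathrm{Re}\,Z$ one can vary $\mathrm{Im}\,Z$ over a half-space.
Completeness lets us move to a \emph{cusp}, a point where the classes with real central charge span a hyperplane.
On a flat surface this happens when a single horizontal cylinder fills the surface.

By the classification of Felikson--Shapiro--Tumarkin~\cite{fest}, the horizontal classes at a suitable cusp are governed by a ribbon graph.
Comparing two cusps shows that this graph has exactly the faces needed to glue in one cylinder, which produces a flat surface.
Finally, a convexity argument shows that the horizontal invariants determine all others.

\subsubsection{Relation to work of Cecotti--Vafa.}
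Using~\cite{fest}, Cecotti--Vafa~\cite{cv} classified those $\mc N=2$ theories whose central charges vary freely and which have a BPS quiver.
They observed that theories of closed surfaces of higher genus have no such quiver, and asked whether there are further examples without one.
A BPS quiver requires a gap in the set of phases, and transitivity excludes such a gap.
Theorem~\ref{main} answers a version of their question for BPS spectra: in rank at least $12$, the positive, tame and complete components are the $\Sigma_{g,n}$.

Several steps have precedents.
Cecotti~\cite{cecotti} proposed that the light states at weak coupling determine the whole spectrum, and ribbon graphs at points of maximal alignment appear in~\cite{glpy}.
Dense sets of phases were produced from wild Kronecker quivers in~\cite{dhkk}.
The half-space property is modeled on the corresponding fact for translation surfaces~\cite{mw}.

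\subsection{3CY categories}

Let $\mc C$ be a proper 3CY category with numerical Grothendieck group $\Gamma$, and $\mc S$ a component of its space of numerical stability conditions.
We say that $\mc S$ \textbf{has positive DT invariants} if the following hold.
\begin{itemize}
\item The construction of~\cite{ks} gives a continuous map $\mc S\to\Stab(\Gamma)$, compatible with autoequivalences and with $\widetilde{GL}{}^+(2,\RR)$.
\item At generic points $\Omega(\gamma)$ is a character of $SU(2)$, and is non-zero if $\gamma$ is the class of a stable object.
\end{itemize}
Our second main result is the following (see Subsection~\ref{sec_proof}).

\begin{theorem}\label{intro2}
Suppose that $\mc S$ has positive DT invariants and dimension at least $12$, and that its Teichm\"uller flow is transitive modulo scaling and autoequivalences.
Then the universal covers of $\mc S$ and of some $\mc Q_{g,n}$ are isomorphic, compatibly with central charges and DT invariants.
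\end{theorem}

\subsection{Outline}

Section~\ref{sec_data} collects general facts about stability data.
In Section~\ref{sec_dyn} we deduce tameness and completeness from transitivity.
Section~\ref{sec_surf} describes the invariants~\eqref{count} near horizontally periodic surfaces.
In Section~\ref{sec_cusp} we construct the surface and prove the main results.

\section{Stability data}\label{sec_data}

In this section we discuss how far stability data can be deformed, and describe their local structure in terms of quivers.

\subsection{Deformations}

We recall the definitions from~\cite[Section 2]{ks}.
The quantum torus is spanned over $\QQ(y)$ by symbols $x^\gamma$ with $x^\alpha x^\beta=y^{\langle\alpha,\beta\rangle}x^{\alpha+\beta}$.
We say that $\alpha$ and $\beta$ \textbf{commute} if $\langle\alpha,\beta\rangle=0$.
A point $\sigma\in\Stab(\Gamma)$ consists of an additive map $Z=\rho+i\lambda:\Gamma\to\CC$ and coefficients $a(\gamma)=a(-\gamma)\in\QQ(y)$, $\gamma\neq0$.
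The $\gamma$ with $a(\gamma)\neq0$ are the \textbf{classes of $\sigma$}.
They are required to satisfy the support property $\|\gamma\|\leq M|Z(\gamma)|$.

Each ray $\ell\subset\CC$ carries an element
\[
A_\ell=\exp\sum_{Z(\gamma)\in\ell}a(\gamma)x^\gamma .
\]
A class is \textbf{horizontal} if $\lambda(\gamma)=0$, and $A_{\RR_{>0}}$ is the \textbf{horizontal element}.
The point $\sigma$ is \textbf{generic} if $Z$ maps no sublattice of rank two to a line.
In that case $\Omega(\gamma)=\sum_k\Omega_k(\gamma)y^k$ is defined by
\[
A_\ell=\prod_{Z(\gamma)\in\ell}\prod_k\mathbf E\big((-y)^kx^\gamma\big)^{(-1)^k\Omega_k(\gamma)},\qquad \mathbf E(x)=\prod_{j\geq0}(1+y^{2j+1}x)^{-1}.
\]

The space $\Stab(\Gamma)$ is Hausdorff, the map $\sigma\mapsto Z$ is a local homeomorphism, and the support property is locally uniform.
A path $Z_t$ starting at $Z$ lifts to a path starting at $\sigma$ if some quadratic form is non-negative on the classes of $\sigma$ and negative definite on every $\ker Z_t$.
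We use the wall-crossing formula in the following form.

\begin{quote}
Fix $\sigma_0$ and $R$. For $\sigma$ near $\sigma_0$ and $\|\gamma\|\leq R$, the element $(a_\sigma(\gamma)-a_{\sigma_0}(\gamma))x^\gamma$ is a linear combination of iterated commutators of elements $a_{\sigma_0}(\gamma_j)x^{\gamma_j}$. Here $\gamma=\sum\gamma_j$ is a \emph{splitting}, i.e.\ the $Z_0(\gamma_j)$ lie on one ray. The coefficients depend only on the two central charges. The same holds with $a_\sigma(\gamma_j)$ in place of $a_{\sigma_0}(\gamma_j)$.
\end{quote}

Along a lifted line segment we can therefore \textbf{trace} a class in either direction: subdivide the segment and apply this rule between consecutive points.
By the uniform support property, the sum of the numbers $|Z(\gamma_j)|$ grows by a bounded factor in the process, so only finitely many classes are involved.
In the first step we may assume that the parts are aligned at the starting point.

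\begin{lemma}\label{cross}
Suppose that $\rho+i(\lambda+t\nu)$, $0\leq t\leq1$, lifts to a path $\sigma_t$, and that $\sigma_0$ has a class $\gamma$ with $\lambda(\gamma)>0\geq(\lambda+\nu)(\gamma)$.
Then some $\sigma_t$ with $t>0$ has a horizontal class $\gamma'$ with $\lambda(\gamma')>0$.
\end{lemma}

\begin{proof}
Put $\lambda_t=\lambda+t\nu$.
Include in the subdivision $(t_j)$ all times at which one of the classes involved crosses the real axis.
Suppose that $\beta$ is a class at $t_j$ with $\lambda_{t_j}(\beta)>0\geq\lambda_1(\beta)$.
It is a sum of classes at $t_{j+1}$ which are aligned at $t_j$ or at $t_{j+1}$.
If they are horizontal at the time of alignment, then one of them has $\nu<0$ and we are done.
Otherwise they lie in the upper half-plane at that time, and one of them has $\lambda_1\leq0$.
At $t_{j+1}$ this part is either horizontal, and we are done, or can take the role of $\beta$.
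\end{proof}

Define $p:\Gamma_\RR\to\Gamma_\RR^*$ by $p(v)=\pm\langle v,\cdot\rangle$, with the following choice of sign.
Let $\langle\alpha,\beta\rangle=1$ and $Z(\alpha),Z(\beta)>0$, and consider the wall described by the pentagon identity for $\mathbf E(x^\alpha)$ and $\mathbf E(x^\beta)$.
Adding $p(\alpha+\beta)$ to $\lambda$ should lead to the side with three factors.

The \textbf{volume} is $\vol(\rho+i\lambda)=\rho(p^{-1}\lambda)$.
If it vanishes nowhere on a component $\Sigma$, then it has a constant sign $\varepsilon$ there.
In that case we define $\xi_\rho\in\Gamma_\RR$ and a half-space $\HH_\rho\subset\Gamma_\RR^*$ by
\[
\mu(\xi_\rho)=\varepsilon\,\vol(\rho+i\mu),\qquad \HH_\rho=\{\mu\mid\mu(\xi_\rho)>0\}.
\]

Let $K(\sigma)$ be the closed convex cone spanned by the classes with $\lambda>0$.
Let $C(\sigma)\subset K(\sigma)$ be the cone spanned by all limits of sequences $\gamma_k/\lambda(\gamma_k)$, where the $\gamma_k$ are such classes and $\rho(\gamma_k)/\lambda(\gamma_k)\to0$.
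It is zero or has a compact base.

\begin{lemma}\label{leaf}
Let $\sigma\in\Sigma$ have central charge $\rho+i\lambda$.
\begin{enumerate}
\item[(a)] $K(\sigma)$ is constant along paths on which $\lambda$ is constant.
\item[(b)] If $\mu>0$ on $C(\sigma)\setminus0$, then the segment from $\rho+i\lambda$ to $\rho+i\mu$ lifts.
\end{enumerate}
If the volume vanishes nowhere on $\Sigma$, then moreover:
\begin{enumerate}
\item[(c)] $\xi_\rho$ lies in $C(\sigma)$ and in the interior of $K(\sigma)$.
\item[(d)] If $|\nu|\leq M'|\lambda|$ on the classes of $\sigma$ for some $M'$, then $\vol(\nu+i\lambda)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The parts of a splitting lie on the same side of the real axis as their sum.

(b) We may rescale real and imaginary parts.
After shrinking $\mu$, the functional $\nu=\mu-\lambda$ satisfies $|\nu|\leq\kappa\lambda$ on $C(\sigma)$ for some $\kappa<1$.
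After multiplying $\rho$ by a large constant and increasing $\kappa$ slightly, we have $|\nu|\leq\kappa|Z|$ on all classes.
For small $b>0$ the form
\[
\kappa^2|Z|^2-\nu^2+b\,(M^2|Z|^2-\|\cdot\|^2)
\]
is non-negative on the classes and negative definite on $\ker(Z+it\nu)$ for $0\leq t\leq1$.

(c) By (b), every $\mu$ which is positive on $C(\sigma)\setminus0$ has $\mu(\xi_\rho)>0$.
Hence $\xi_\rho\in C(\sigma)$.
By (a), $K(\sigma)$ then contains $\xi_{\rho'}$ for all $\rho'$ near $\rho$.

(d) Apply (c) after rotating by a right angle.
It shows that $p^{-1}\lambda$ lies in the span of the horizontal limit directions of classes, and $\nu$ vanishes on these.
\end{proof}

\subsection{Seeds}\label{sec_seed}

From now on all components are positive.
Let $A$ be the horizontal element at $\sigma$; other rays are treated by rotation.
A functional $\theta$ gives a unique factorization $A=A_+A_\theta A_-$ into elements supported where $\theta>0$, $\theta=0$ and $\theta<0$.
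Up to any given order, $A_\theta$ is the horizontal element at $\rho+i(\lambda+\epsilon\theta)$ for small $\epsilon>0$.

For $\theta$ generic in the hyperplane $\theta(\gamma)=0$, the element $A_\theta$ defines an invariant $\Omega_\theta(\gamma)$.
These are the values of $\Omega(\gamma)$ at generic points near $\sigma$, and together they form a \emph{scattering diagram}.
We write $\Oin(\gamma)$ and $\Oout(\gamma)$ for the values near $\theta=-p(\gamma)$ and $\theta=p(\gamma)$, respectively.
They are well-defined, since the parts of a splitting of $\gamma$ at these points commute with $\gamma$.

\begin{df}
The \textbf{seed} of $A$ is the multiset which contains $\Oin_k(\gamma)$ copies of $\gamma$ of \textbf{weight} $k$, for all $\gamma$ and $k$.
Its \textbf{quiver} has these vectors as vertices, $\max(0,\langle S,T\rangle)$ arrows from $S$ to $T$, and a loop at each vertex of odd weight.
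A vertex is \textbf{central} if it commutes with all others.
A \textbf{block} is a connected component with at least two vertices.
\end{df}

We need two known results.

\begin{enumerate}
\item[(S1)] The element $A$ is determined by its seed, which can be prescribed freely (\cite[Section 3]{ks2}, \cite[Section 1.2]{ghkk}).
\item[(S2)] If $\Oin$ has non-negative coefficients, then so do all $\Omega_\theta$ (Davison--Mandel~\cite{dm}).
\end{enumerate}

By (S1), $A$ is a commuting product of one factor for each block and each central vector.
Factorization is compatible with maps of lattices which preserve the pairing.
So if $I$ indexes the seed, then $A$ is the image of an \textbf{unfolded} element whose seed is the basis of $\ZZ^I$.
The invariants $\Omega_\theta$, $\Oin$ and $\Oout$ of $\gamma$ are sums of unfolded invariants of lifts of $\gamma$.
The unfolded invariants of a vector supported on a subquiver depend only on that subquiver.
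In particular those of a basis vector are constant, so by (S2)
\begin{equation}\label{mono}
\Omega_\theta(\gamma)\geq\Oin(\gamma)\qquad\text{coefficientwise.}
\end{equation}

\begin{lemma}\label{persist}
\begin{enumerate}
\item[(a)] A vector of a seed at $\sigma$ belongs to the seed of its ray at all nearby points, with the same weight and at least the same multiplicity.
\item[(b)] Let $Z(\gamma)>0$. Along a lift of $\rho+i(\lambda+tp(\gamma))$ the invariant $\Oin(\gamma)$ is non-decreasing in $t$. Likewise $\Oout\geq\Omega_\theta$ in the unfolded diagram.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is~\eqref{mono}.
In (b), the value of $\Oin(\gamma)$ just before a time $t$ is its value at $t$, and its value just after is $\Oout(\gamma)$ at $t$.
Now apply~\eqref{mono}.
The same argument applies along a line in the unfolded diagram.
\end{proof}

Suppose that the classes on a ray span a plane $L$ with non-zero pairing.
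Then two vertices are joined unless they are proportional, and loops are the only oriented cycles.
On one side of the wall, $A$ is the ordered product of the factors of the seed, which is the counting series of representations of the quiver.
The other side, which we call \textbf{outgoing}, is reached by adding $p(v)$ to $\lambda$ for any $v\in L$ with $\rho(v)>0$.
There the unfolded invariants are the DT invariants of the quiver, up to even powers of $y$.
By~\cite{mr} these are Poincar\'e polynomials for the intersection cohomology of the moduli spaces, and are non-zero exactly when stable representations exist.

\begin{df}
$\Sigma$ is \textbf{tame} if in this situation the quiver is always Dynkin or Euclidean.
\end{df}

The possible graphs are then $A_2$, $A_3$, $D_4$, $\tilde A_1$, $\tilde A_2$, $\tilde A_3$ and $\tilde D_4$.
Their representation theory gives the following.

\begin{enumerate}
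\item[(S3)] The numbers $\Oout(\gamma)|_{y=1}$ are bounded by an absolute constant. Odd weights occur only in the Euclidean cases, at the null root. In these four cases the terms of even weight on the ray of the null root have total multiplicity $0$, $2$, $4$ and $6$, respectively.
\end{enumerate}

\section{Consequences of transitivity}\label{sec_dyn}

In Subsection~\ref{sec_tc} we extract from the dynamics the two properties used in the rest of the paper.
Subsection~\ref{sec_mut} relates tameness to quiver mutation.

\subsection{Tameness and completeness}\label{sec_tc}

\begin{df}
Suppose that the volume vanishes nowhere on $\Sigma$.
A point over $\rho+i\lambda$ is \textbf{good} if it lies on a continuous section of $\Sigma$ over $\{\rho+i\mu\mid\mu\in\HH_\rho\}$.
We call $\Sigma$ \textbf{complete} if the volume vanishes nowhere and good points are dense.
\end{df}

In a complete component any point can be made good by a small change of $\rho$ alone.

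\begin{prop}\label{dyn}
A transitive component is tame and complete.
\end{prop}

\begin{proof}
The sign of the volume is invariant under the flow, scaling and $G$.
Near a zero the volume takes both signs, so by transitivity it has no zeros.
By Baire's theorem, a residual set of points $\sigma$ are generic and \emph{recurrent}, meaning that $\phi_kg_{t_k}\sigma\to\sigma$ for some $\phi_k\in G$ and $t_k\to\infty$.
No scaling is needed here, because the volume is preserved.

\emph{Step 1: Tameness.}
Suppose that at $\sigma_0$ the horizontal classes span a plane $L$ with non-zero pairing, and that the quiver is neither Dynkin nor Euclidean.
It contains a finite connected wild subquiver.
The dimension vectors in the interior of its fundamental region are Schur roots~\cite{kac}, hence carry stable representations on the outgoing side~\cite{schofield}.
Choose two of them with independent images $\alpha,\beta\in L$.

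Let $\sigma$ be a generic point near $\sigma_0$ on the outgoing side, and put $\epsilon=|Z(\alpha)\wedge Z(\beta)|$.
Let $\gamma$ be a positive integral combination of $\alpha$ and $\beta$, and rotate so that $Z(\gamma)>0$.
Then $\lambda=tp(\gamma)$ on $L$, where $t>0$ and $t\|\gamma\|=O(\epsilon)$ uniformly in $\gamma$.
Subtracting $tp(\gamma)$ from $\lambda$ leads to a point near $\sigma_0$ at which $L$ is horizontal.
By Lemma~\ref{persist} its seed contains the wild subquiver, and hence $\Omega(\gamma)\neq0$ at $\sigma$.

Now rotate so that the imaginary axis lies strictly between $Z(\alpha)$ and $Z(\beta)$.
This is an open condition, so we may take $\sigma$ recurrent.
By Minkowski's theorem, for each $t$ there is a non-zero $\gamma\in\ZZ\alpha+\ZZ\beta$ with $|g_tZ(\gamma)|\leq2\sqrt\epsilon$.
For large $t$ the vector $Z(\gamma)$ is almost vertical, so $\gamma$ is a class of $\sigma$.
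But near the rotations of $\sigma_0$ the numbers $|Z(\gamma)|$ have a fixed positive lower bound.
For small $\epsilon$ this contradicts recurrence.

\emph{Step 2: Functionals dominated by $\lambda$.}
Let $N(\sigma)$ be the space of those $\mu$ for which $\mu/\lambda$ is bounded on $K(\sigma)\cap\{\lambda>0\}$.
Let $B(\sigma)\subset N(\sigma)$ be the subset where this ratio has infimum $0$ and supremum $1$.
It is compact by Lemma~\ref{leaf}(c), contains no multiple of $\lambda$, and is empty only if $N(\sigma)=\RR\lambda$.
The function
\[
f(\sigma)=\max_{\mu\in B(\sigma)}\mu(\xi_\rho)/\lambda(\xi_\rho)\ \in[-\infty,\infty)
\]
is invariant under the flow, scaling and $G$.
The set of points having a given class is Borel, so the superlevel sets of $f$ are analytic and have the Baire property.
By the topological zero-one law~\cite[8.46]{kechris}, $f$ is equal to a constant $b$ on a residual set.

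Suppose that $b$ is finite.
For fixed $\lambda$ the set $B$ does not depend on $\rho$, by Lemma~\ref{leaf}(a), so $f$ is continuous in $\rho$.
By the Kuratowski--Ulam theorem there is a $\lambda$ such that $f=b$ on an open set of $\rho$.
Let $\mu$ attain the maximum at one of these $\rho$.
Then the linear function $(\mu-b\lambda)(\xi_\rho)$ of $\rho$ has a local maximum, so $\mu=b\lambda$, a contradiction.
Hence $N(\sigma)=\RR\lambda$ on a residual set.

\emph{Step 3: Completeness.}
Let $\sigma$ be generic and recurrent, with $N(\sigma)=\RR\lambda$.
Write $Z_k=\rho_k+i\lambda_k$ for the central charge of $\sigma_k=\phi_kg_{t_k}\sigma$.
Given any functional $\mu$, choose $M'$ with $|\mu|\leq M'|Z|$ on the classes of $\sigma$.
Then $\mu_k=e^{-t_k}\mu\circ\phi_k^{-1}$ satisfies
\[
|\mu_k|\leq M'|e^{-2t_k}\rho_k+i\lambda_k|\qquad\text{on the classes of }\sigma_k.
\]
As $\sigma$ is generic, each of its classes is a class of $\sigma_k$ for large $k$, and these classes span $\Gamma_\RR$.
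So a subsequence of $(\mu_k)$ converges to an element $b\lambda$ of $N(\sigma)$.
By the uniform support property, $|\mu_k-b\lambda_k|\leq\epsilon_k|Z_k|$ on the classes of $\sigma_k$, where $\epsilon_k\to0$.
Transporting this back gives $|\mu-b\lambda|\leq\epsilon_k\lambda$ on $C(\sigma)$.

Thus every functional is proportional to $\lambda$ on $C(\sigma)$.
By Lemma~\ref{leaf}(c), $C(\sigma)$ is the ray through $\xi_\rho$, and by Lemma~\ref{leaf}(b), $\sigma$ is good.
\end{proof}

\subsection{Finite mutation type}\label{sec_mut}

If all weights are even, then the unfolded diagram of a finite quiver is its quantum cluster scattering diagram, up to rescaling of the variables.
The diagrams of mutation equivalent quivers differ by a piecewise linear map which preserves the invariants on the walls~\cite[Appendix A]{dm}.
Each mutation of the quiver corresponds to a basis of $\ZZ^I$ and to a chamber of the diagram, consisting of the functionals positive on this basis.

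\begin{prop}\label{tame}
Every seed of a tame component has the following properties.
\begin{enumerate}
\item[(a)] Vectors of odd weight are central.
\item[(b)] There are finitely many non-central vectors. No quiver mutation equivalent to theirs has more than two arrows between two vertices.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose that $S$ has odd weight and $\langle S,T\rangle\neq0$.
Perturb $\lambda$ so that only the span of $S$ and $T$ stays horizontal.
By Lemma~\ref{persist}(a) the new quiver has a loop and a second vertex, contradicting tameness.

(b) Suppose that a finite subquiver has a mutation with $m\geq3$ arrows between two vertices.
Then the DT invariants of the $m$-Kronecker quiver occur in the unfolded diagram.
Their values at $y=1$ are unbounded, since the dimension vectors $(k,k+1)$ have smooth projective moduli spaces of growing dimension.
By Lemma~\ref{persist}(b), $\Oout(\gamma)-\Oin(\gamma)$ takes arbitrarily large values at $y=1$.

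On the other hand, follow a generic line with direction $p(\gamma)$ in the hyperplane $\theta(\gamma)=0$.
The last change of $\Omega_\theta(\gamma)$ happens where the relevant classes span a plane with non-zero pairing.
By tameness and (S3), the value of $\Oout(\gamma)$ is then bounded, a contradiction.

In particular all pairings are bounded by $2$.
So the vectors of the seed define only finitely many functionals on its span.
If five vectors defined the same non-zero functional, then together with a sixth they would form a star with five legs, which has infinite mutation class~\cite{br}.
\end{proof}

\section{Seeds of flat surfaces}\label{sec_surf}

In this section we describe the seeds of $\Sigma_{g,n}$ at horizontally periodic surfaces.
They serve as the models with which $\Sigma$ will be compared, and also let us compute with the scattering diagram of a ribbon graph.

\subsection{Quivers of closed surfaces}

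A \textbf{spine} is a connected ribbon graph whose vertices have valence $3$ or $1$.
It determines a closed oriented surface $F$, with a puncture in each face and at each univalent vertex.
Spines with two vertices give the once-punctured torus or a \textbf{pair of pants}, i.e.\ a sphere with three punctures.
A single edge is an example of the latter.

Suppose that $F$ is not a pair of pants.
Let $Q(F)$ be the quiver of the ideal triangulation dual to the spine~\cite{fost}.
Its vertices are the edges, with two exceptions: an edge ending at a univalent vertex is doubled, and a loop together with its stem is replaced by a doubled stem.
The two copies $S,S'$ are called \textbf{twins}.

The puncture $j$ at such a vertex, or inside such a loop, has the vector $c_j=S'-S$ in $\ZZ^I$.
The vector of any other puncture, or of a simple closed curve, is the sum of the edges along it, where going along a doubled edge and back counts as $S+S'$.
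We denote a curve and its vector by the same letter.
Curves are always essential and non-peripheral.
We use the following facts from~\cite{fost,ft,fg}.
\begin{itemize}
\item The $c_j$ are a basis of the kernel of the pairing, and are preserved up to sign by mutation. The pairing has rank $6g-6+2s$ if $F$ has genus $g$ and $s$ punctures.
\item Shear coordinates identify integral laminations with $\ZZ^I$. Under mutation they transform like the arrows at an additional vertex.
\item The values of $p(c)$ on the basis are a fixed multiple of the shear coordinates of $c$. So a weighted multicurve $\sum h_ic_i$ is determined by $\sum h_ip(c_i)$.
\end{itemize}

\begin{lemma}\label{maximal}
If a seed of a tame component contains $Q(F)$ as a full subquiver, then $Q(F)$ is a block.
\end{lemma}

\begin{proof}
A further vertex joined to $Q(F)$ defines a non-empty lamination.
Its orbit under the mapping class group is infinite.
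Hence its shear coordinates are unbounded over all triangulations, contradicting Proposition~\ref{tame}(b).
\end{proof}

\begin{lemma}\label{punct}
Suppose that the pairing of $Q(F)$ has rank at least $8$.
Then a difference $S-S'$ of two vertices lies in the kernel only if they are twins.
Moreover, the set $\{\pm c_j\}$ depends only on the quiver.
\end{lemma}

\begin{proof}
Collapse all loops to univalent vertices.
Suppose that $S-S'=\sum\epsilon_jc_j$, where $S,S'$ are not twins.
Give each edge the sum of the numbers $\epsilon$ of the faces on its two sides.
Then one edge has value $1$, one has value $-1$, and all others have value $0$.
In particular there are $f\geq2$ faces.
If there are $u$ univalent vertices, then there are $4g-4+2f+u\geq5$ trivalent ones.
So some trivalent vertex $v$ avoids both special edges, and the faces at $v$ have $\epsilon=0$.

Starting from $v$, cross edges until reaching a face $\Phi$ with $\epsilon=0$ which is adjacent to a face with $\epsilon\neq0$.
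By symmetry we may assume that their common edge has value $1$.
At both of its ends the third face must have $\epsilon=-1$.
So $\Phi$ is a bigon bounded by the special edges.
It neither contains $v$ nor is adjacent to a face with $\epsilon=0$, a contradiction.

The number of punctures is the dimension of the kernel.
If there is only one, its vector is twice the sum of all vertices.
Otherwise each puncture lies in a self-folded triangle of some triangulation.
So the $\pm c_j$ are the vectors in the kernel which become differences of two vertices after some mutations.
\end{proof}

\subsection{Horizontally periodic surfaces}

\begin{lemma}\label{cover}
If $\mc S$ has positive DT invariants, then $\mc S\to\Stab(\Gamma)$ is a covering of a connected component.
\end{lemma}

\begin{proof}
The map is a local homeomorphism, so it suffices to lift paths.
Near a compact path in $\Stab(\Gamma)$ the support property is uniform.
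A stable object stays stable at nearby generic points, where its class has $\Omega\neq0$.
So the same constant works for the stability conditions along a partial lift.
By Bridgeland's deformation theorem~\cite{bridgeland}, the lift extends.
\end{proof}

By~\cite{h1} this applies to $\mc Q_{g,n}$.
(The only stable objects not counted in~\eqref{count} are closed saddle connections, and these bound cylinders of the same class.)
The image is the component $\Sigma_{g,n}$.
It is transitive by the Masur--Veech theorem, hence tame and complete by Proposition~\ref{dyn}.

Suppose that a surface in $\mc Q_{g,n}$ is a union of horizontal cylinders and their boundaries.
Then its horizontal saddle connections form a union of spines.
By~\cite[Section 5.2]{h1}, the pairing of two edges is a sum of signs over their common ends.
So it is given by $Q(F)$, if we assign the classes $S$ and $S+\ell$ to the twins of a stem $S$ with loop $\ell$.

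\begin{lemma}\label{flat}
The horizontal seed of such a surface consists of:
\begin{enumerate}
\item a block $Q(F)$ of weight $0$ for each spine which is not a pair of pants;
\item two central vectors, of weights $\pm1$, for each horizontal cylinder;
\item central vectors of weight $0$ coming from spines with two vertices.
\end{enumerate}
For a pair of pants, the vectors in (3) include all edges which are not loops.
For a single edge joining two poles they are four copies of that edge.
\end{lemma}

\begin{proof}
Consider a small generic perturbation.
An edge with distinct ends persists as a saddle connection.
A stem and its loop form two corners of angle $\pi$ along an adjacent cylinder.
One of these becomes smaller than $\pi$, giving a saddle connection of class $S+\ell$.
By~\eqref{count}, the seed therefore contains all edges other than loops, and all the quivers $Q(F)$.
The latter are blocks by Lemma~\ref{maximal}.
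There are no other non-central vectors, since the edges span the horizontal classes and the edges of a pair of pants are central.

For a central class, $\Oin$ is the value of $\Omega$ on the perturbed surface.
An almost horizontal geodesic of bounded length on this surface lies in an old cylinder or close to one spine.
If the spine has more than two vertices, then a saddle connection with distinct ends shares exactly one end with some edge.
Their pairing is odd, so the saddle connection is not central.
A new cylinder is not central either, since its core has non-zero shear coordinates.
This leaves (2) and (3).
\end{proof}

On such a surface $\lambda=\sum h_ip(c_i)$, where the $c_i$ are the cores of the cylinders and the $h_i$ are a fixed multiple of their heights.
This multiple is positive by Lemma~\ref{persist}(b), because a cylinder can be destroyed by lowering its height.

Now let $Q(F)$ be a seed of weight $0$ in an arbitrary lattice $\Gamma$, where the spine has more than two vertices.
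Suppose that $\rho$ is positive on the seed, and that all $c_j$ map to multiples of a vector $\delta$ with $\rho(\delta)>0$.
A puncture is \textbf{massless} if its class in $\Gamma$ is zero, and \textbf{massive} otherwise.
Only punctures belonging to twins can be massless.
We draw these as univalent vertices.
We draw the other twins as stems with loops, ordered so that $\rho(S')>\rho(S)$.
Then $\rho$ assigns positive lengths to the edges of the spine.

\begin{lemma}\label{cut}
Let $A$ be the element with this seed, and let $\theta$ be a rational functional with $\theta(\delta)=0$.
On the span of the seed, $\theta=\sum h_ip(c_i)$ for a unique multicurve with weights $h_i>0$.
The seed of $A_\theta$ is described by Lemma~\ref{flat}, applied to cylinders with cores $c_i$ and to spines of the pieces of $F$ cut along the $c_i$.
The univalent vertices of these spines are the massless punctures.
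\end{lemma}

\begin{proof}
Glue the spine to its mirror image, using one cylinder for each face.
On the resulting flat surface the edges of the first copy are linearly independent.
Their span maps to $\Gamma$, and by Lemma~\ref{flat} and (S1) the factor of the first block maps to $A$.

As $\theta$ vanishes on the faces, we can add $i\epsilon\theta$ to the periods of the first copy while keeping those of the second copy and all real parts.
We do this so that all imaginary parts are rational.
The new surface is horizontally periodic.
The old cylinders and the second copy persist, and a neighborhood of the first copy decomposes into cylinders $c_i$ and spines of their complement.
This decomposition is independent of $\epsilon$.
Now apply Lemma~\ref{flat} and the formula for $\lambda$.
\end{proof}

\section{Reconstruction of the surface}\label{sec_cusp}

Throughout this section $\Sigma$ is positive, tame and complete, and $d\geq12$.
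In Subsections~\ref{sec_c1} and~\ref{sec_c2} we find a point of $\Sigma$ whose horizontal seed comes from a spine.
After an estimate in Subsection~\ref{sec_c3}, we show in Subsection~\ref{sec_c4} that this is the seed of a flat surface with one cylinder.
Subsection~\ref{sec_proof} completes the proofs of the main results.

\subsection{Cusps}\label{sec_c1}

\begin{df}
A \textbf{cusp} is a point $\sigma\in\Sigma$ whose horizontal classes span a hyperplane $\Lambda\subset\Gamma_\RR$.
It is \textbf{connected} if its horizontal seed has only one block.
\end{df}

At a cusp the kernel of the pairing on $\Lambda$ is spanned by a rational vector $\delta$, and $\lambda$ is proportional to $p(\delta)$.
Since the volume is non-zero, we may assume that $\rho(\delta)>0$.
We call $\lambda(\gamma)$ the \textbf{height} of $\gamma$, also after deforming $\sigma$.
Heights form a discrete set.
We write $A$ for the horizontal element and $K=K(\sigma)$.
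Neither is affected by a small change of $\rho$, so we may always take $\sigma$ to be good.

\begin{lemma}\label{cusp}
Let $\sigma$ be a cusp.
\begin{enumerate}
\item[(a)] There is an $M'$ such that $\mathrm{dist}(\gamma,\RR\delta)\leq M'\lambda(\gamma)$ on $K$. Hence
\[
W=\{\mu\mid\mu(\delta)=0,\ \mu\geq\epsilon\lambda\text{ on }K\text{ for some }\epsilon>0\}
\]
is an open neighborhood of $\lambda$ among the functionals vanishing on $\delta$.
\item[(b)] For $\mu\in W$ the segment from $\lambda$ to $\mu$ lifts. Along it, the invariants of height zero are obtained by factorizing $A$. After the starting point the horizontal element is $A_\mu$, and every class in the upper half-plane is a sum of classes of $\sigma$ of positive height and vectors of height zero with $\mu>0$.
\item[(c)] $\delta$ lies in the span of each block.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $S$ be a vector of the seed.
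For small $|t|$ it stays in the horizontal seed at $\lambda+tp(S)$.
Any vector $T$ of that seed has $|\lambda(T)|=|t\langle S,T\rangle|\leq2|t|$, and so has height zero.
By Lemma~\ref{cross}, $|\langle S,\gamma\rangle|/\lambda(\gamma)$ is bounded on classes of positive height.
The claim follows, as the functionals $p(S)$ span the annihilator of $\delta$.

(b) The segment lifts by Lemma~\ref{leaf}(b).
We argue by induction along a subdivision.
After the first step every class is a sum of classes of $\sigma$ lying on one ray.
So it is either horizontal of height zero or, up to sign, a sum of the stated kind.
Such a sum stays in the upper half-plane along the segment.
Hence later splittings preserve this description, and classes of height zero split only into classes of height zero.

(c) Suppose that $\nu(\delta)=0$ and that $\nu\geq0$ on the seed.
By (a), the limit directions of classes along the positive real axis lie in the cone spanned by $\delta$ and the seed.
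By Lemma~\ref{leaf}(b), rotated by a right angle, the path $\rho+s\nu+i\lambda$ lifts for all $s\geq0$.
So $\xi_\rho+s\xi_\nu\in K$ for all $s\geq 0$, and therefore $\xi_\nu\in K\cap\Lambda\subset\RR\delta$.
Thus $\nu$ vanishes on $\Lambda$.

By Stiemke's lemma, some combination of all non-central vectors with positive coefficients lies in $\RR\delta$.
Its part in any one block commutes with $\Lambda$ and has $\rho>0$.
So this part is a non-zero multiple of $\delta$.
\end{proof}

\begin{prop}\label{exists}
$\Sigma$ contains a connected cusp.
\end{prop}

\begin{proof}
We work on the section over $\HH_\rho$ through a good point, and use the following move.
Let $X$ be a finite part of the horizontal seed at $\lambda$, spanning a subspace of dimension at most $d-2$.
Choose $\nu\neq0$ which vanishes on $X$ and on $\xi_\rho$.
The line $\lambda+t\nu$ lies in $\HH_\rho$.
Since $K$ has interior, Lemma~\ref{cross} shows that, for a suitable sign of $\nu$, a class with $\lambda\neq0$ becomes horizontal at some time $t>0$.

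Fix a bound for $|\rho|$ on this class and on $X$, and stop at the first time $t_1>0$ at which such a class within this bound is horizontal.
Up to this order the horizontal element is constant for $0<t<t_1$, and its seed contains $X$.
So the vectors in $X$ have non-zero invariants in the scattering diagram at $t_1$.
We conclude that at $t_1$:
\begin{itemize}
\item the horizontal span contains $X$ and a vector with $\lambda\neq0$;
\item a block contained in $X$ lies in the span of a single block.
\end{itemize}

Take $X$ to span the horizontal classes and to contain all blocks.
Repeating the move, we reach a cusp from any starting point, without decreasing the largest rank of the pairing on a block.

Choose a cusp and a block $Q$ for which this rank $r$ is maximal, and suppose that $r<d-2$.
By Lemma~\ref{cusp}(c), the span of $Q$ contains $\delta$ and has dimension $r+1\leq d-3$.
Apply the move with $X=Q$.
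We obtain a block whose span contains $Q$, and a vector $T$ of the new seed with $\langle\delta,T\rangle\neq0$.
Then $T$ belongs to this block, which therefore has rank at least $r+2$.
Passing to a cusp gives a contradiction.
So $r=d-2$, which leaves no room for a second block.
\end{proof}

\subsection{The spine of a connected cusp}\label{sec_c2}

The theorem of Felikson--Shapiro--Tumarkin~\cite{fest} implies that a connected quiver of finite mutation type with at least $11$ vertices comes from a triangulation of a marked surface.
This surface may have boundary.

\begin{prop}\label{closed}
The block of a connected cusp is $Q(F)$ for a closed surface $F$, and has weight $0$.
\end{prop}

\begin{proof}
The block spans $\Lambda$, so it has at least $d-1\geq11$ vertices.
By Proposition~\ref{tame} it comes from a marked surface $F$.
Suppose that $F$ has boundary.

We first describe the kernel of the pairing on $\ZZ^I$.
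Let $\epsilon$ be a function on the marked points which takes opposite values at the ends of each boundary segment.
Give an arc with ends $z,z'$ the coefficient $\epsilon(z)+\epsilon(z')$, and give the twins of a self-folded triangle at $z$ with puncture $j$ the coefficients $\epsilon(z)\pm\epsilon(j)$.
These vectors lie in the kernel, and span it by~\cite[Theorem 14.3]{fost}.

Consider systems of disjoint arcs with ends on the boundary and positive weights.
Call a system \emph{balanced} if the weighted sum of $\epsilon(z)+\epsilon(z')$ over its arcs vanishes for every $\epsilon$.
Take a balanced system with the largest number of arcs.
We claim that it cuts $F$ into disks with at most one puncture.
If a piece has two boundary circles, choose sides $zz'$ and $ww'$ on them and add disjoint arcs $zw$ and $z'w'$ with a small weight.
If a piece has one boundary circle but is not such a disk, add a new arc with the same ends as one of its sides.
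In both cases, subtracting the small weight from those chosen sides which are arcs restores the balance.
This proves the claim.

Extend the system to a triangulation, which gives a mutated basis of $\ZZ^I$.
Let $\nu$ be the functional given by the weights on this basis, where the weight of an arc enclosing a self-folded triangle is assigned to both twins.
The vertices with $\nu=0$ form a quiver of finite type.
So finitely many chambers containing $\nu$ in their closure cover a neighborhood of $\nu$, and $\nu$ vanishes on the classes of all walls near $\nu$.
If the system is empty, then the whole block has finite type, and $\nu=p(S)$ has this property for any vertex $S$.
In either case $\nu$ vanishes on the kernel.
So it descends to a non-zero functional on $\Lambda$ with $\nu(\delta)=0$, which we extend to $\Gamma_\RR$.

Fix a small $b>0$, and let $\mu\in W$ be close to $\lambda+b\nu$.
By Lemma~\ref{cusp}(b), $\nu$ vanishes on all horizontal classes at $\mu+t\nu$ for small $|t|$.
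By Lemma~\ref{cross}, $|\nu|\leq M'|\mu|$ on the classes at $\mu$, for some $M'$.
So $\vol(\nu+i\mu)=0$ by Lemma~\ref{leaf}(d).
As $\mu$ ranges over an open subset of the annihilator of $\delta$, it follows that $\nu$ is a multiple of $p(\delta)$.
Then $\nu$ vanishes on $\Lambda$, a contradiction.

Finally, by Lemma~\ref{punct} at most two vertices have the same class.
Their weights are even, and a character of $SU(2)$ of dimension at most two with even weights is constant.
\end{proof}

The punctures of $F$ have classes in $\RR\delta$, so Lemma~\ref{cut} applies.
At least one puncture is massive, by Lemma~\ref{cusp}(c).

\subsection{Classes of least height}\label{sec_c3}

On a flat surface, a saddle connection parallel to a cylinder cannot cross it.
Proposition~\ref{tame}(a) is the abstract form of this fact, and we use it to locate the classes of positive height.

Let $\sigma$ be a connected cusp, with surface $F$.
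Let $D$ be a non-empty set of one of two kinds:
\begin{enumerate}
\item[(i)] the set of classes of $\sigma$ of positive height;
\item[(ii)] the set of $\gamma$ of positive height with $a(\gamma)\neq a'(\gamma)$, where $\sigma'=(Z,a')$ is a cusp with the same central charge and horizontal element, in any positive, tame and complete component.
\end{enumerate}
In (ii) we allow $\sigma'$ to be defined on another lattice in $\Gamma_\QQ$, adjoining a root of $y$ if necessary.
Let $D_0\subset D$ be the subset of elements of least height.
It is finite modulo $\RR\delta$ by Lemma~\ref{cusp}(a).

\begin{prop}\label{extreme}
Let $\theta=\sum h_ip(c_i)$ for a multicurve on $F$ with positive rational weights.
\begin{enumerate}
\item[(a)] $\theta\geq0$ on $K$. Moreover, $\lambda$ is a positive multiple of $p(\delta)$.
\item[(b)] The minimum of $\theta$ on $D_0$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
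(a) We may take $\sigma$ good and $\theta=p(c)$.
By Lemmas~\ref{cusp}(b) and~\ref{cut}, $c$ is a vector of odd weight in the horizontal seed at $\lambda+tp(c)$ for small $t>0$.
By Lemma~\ref{persist}(b) it remains so as long as this ray stays in $\HH_\rho$.
All horizontal classes then commute with $c$, and so have height zero.
By Lemma~\ref{cross}, $\lambda+tp(c)\geq0$ on $K$ for these $t$.

If the ray left $\HH_\rho$, the limit functional would be non-negative on $K$ and zero at the interior point $\xi_\rho$.
It would thus vanish, which is impossible since $p(c)\neq0$ on $\Lambda$.
Hence $p(c)\geq0$ on $K$, and $p(c)\in\HH_\rho$.
As $\vol(\rho+ip(c))=\rho(c)>0$, the volume is positive on $\Sigma$.
This gives the sign of $\lambda$.

(b) Choose $\theta'$ close to $\theta$ such that $\theta'(\delta)=0$ and all $\theta'(c_i)\neq0$.
Let $\gamma$ minimize $\theta'$ on $D_0$.
Since $D_0$ is finite modulo $\RR\delta$, it also minimizes $\theta$.
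It suffices to show that $\gamma$ commutes with each $c=c_i$.

Put $\mu=\lambda+\epsilon\theta'$ for a small $\epsilon>0$.
First replace $\rho$ by $\rho+s\lambda$; this shear changes no invariants.
Then move $\lambda$ to $\mu$.
We choose $s$ so that $\gamma$ and $c$ have parallel central charges at the end.

Order vectors lexicographically by $(\lambda,\theta')$.
By Lemma~\ref{cusp}(b), all classes in the upper half-plane are positive in this order.
So the parts of a splitting are smaller than their sum.
In case (ii), tracing shows that $a$ and $a'$ continue to agree on classes smaller than $\gamma$, and hence that $a(\gamma)-a'(\gamma)$ is constant.
In case (i), no smaller class of positive height appears, and hence $a(\gamma)$ is constant.
So at the end $\gamma$ is a class of the deformed $\sigma$ or of the deformed $\sigma'$.

For both, the part of height zero of the element on the ray of $c$ is $A_{\theta''}$, where
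\[
\theta''=\theta'-\frac{\theta'(c)}{\rho(c)}\,\rho .
\]
As $\theta''$ is close to $\theta$, its seed contains $c$ with odd weight, by Lemma~\ref{cut} and~\eqref{mono}.
The other classes on the ray have heights of one sign, so they do not affect $\Oin(c)$.
By Proposition~\ref{tame}(a), $\langle c,\gamma\rangle=0$.
\end{proof}

\subsection{Comparison of two cusps}\label{sec_c4}

\begin{prop}\label{glue}
At a connected cusp, $\delta$ can be scaled so that one of the following holds.
\begin{enumerate}
\item $F$ has exactly two massive punctures, both of class $\delta$. The central vectors are two copies of $\delta$, of weights $\pm1$.
\item $F$ has exactly one massive puncture, of class $\delta$. The central vectors are those in (1) and four copies of $\delta/2$ of weight $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\sigma$ good.
If $F$ has positive genus, let $c$ be a non-separating curve.
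Otherwise $F$ has at least eight punctures, and we let $c$ enclose two of them, both massless if possible.
Cutting along $c$ leaves exactly one piece $R$ which is not a pair of pants.
Its pairing has rank $d-4\geq8$.
It contains a massive puncture of $F$, so its span contains $\delta$ and $c$ and has dimension $d-2$.

\emph{Step 1: A second cusp.}
By Proposition~\ref{extreme}(a), the segment from $\lambda$ to $p(c)$ lies in $\HH_\rho$, and lies in $W$ except possibly for its endpoint.
Let $\sigma^*$ be the point over this endpoint.
On the open segment the horizontal element is $B=A_{p(c)}$, whose only block is $Q(R)$.

By Proposition~\ref{extreme}(b) and Lemma~\ref{cross}, a class of non-zero height becomes horizontal on the segment.
This can only happen at $\sigma^*$.
That class does not commute with $\delta$.
As in the proof of Proposition~\ref{exists}, it follows that $\sigma^*$ has a block of rank $d-2$ whose span contains $c$.
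So $\sigma^*$ is a connected cusp, with $c$ in the role of $\delta$.
Let $A^*$ be its horizontal element and $F^*$ its surface.

\emph{Step 2: Punctures.}
By Lemma~\ref{cusp}(b) at $\sigma^*$, we also have $B=A^*_\lambda$.
Lemma~\ref{cut} describes this element by a multicurve $\sum h_ie_i$ on $F^*$.
The $e_i$ are central in the seed of $B$, so they lie in the span of $\delta$ and $c$.
Hence the $p(e_i)$ are proportional on the span of $Q(F^*)$.
So there is a single curve $e$, and its class is not a multiple of $c$.

Since $B$ has only one block, $e$ is either non-separating or cuts off a pair of pants, and the remaining piece has quiver $Q(R)$.
By Lemma~\ref{punct} the two descriptions of this block have the same puncture classes.
In the first they are multiples of $\delta$, together with one or two copies of $c$.
In the second they are multiples of $c$, together with two copies of $e$ if $e$ is non-separating, and one copy otherwise.
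So $R$ contains two massive punctures of $F$ or one, respectively, and each has class $e$.
We scale $\delta$ so that $\delta=e$.

If $F$ were a sphere with fewer than two massless punctures, then $R$ would contain at least five massive ones.
So if $c$ is separating, it encloses two massless punctures.
In all cases, $R$ contains every massive puncture of $F$.

\emph{Step 3: Central vectors.}
By the first description, the central vectors of $B$ are those of $A$, which lie on the ray of $\delta$, together with vectors on the ray of $c$.

Suppose that $e$ cuts off a pair of pants which contains a massive puncture of $F^*$.
Its spine has an edge between the face of class $\delta$ and a face with class on the ray of $c$.
Each face is the sum of its edges, so the edges cannot all lie on these two rays.
Loops do lie on them, as they bound faces.
Lemma~\ref{flat} then gives a central vector on neither ray, a contradiction.

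So any pair of pants cut off by $e$ is a single edge joining two poles.
The second description now shows that the central vectors on the ray of $\delta$ are as stated.
\end{proof}

\subsection{Proof of the main theorems}\label{sec_proof}

The following statement contains Theorem~\ref{intro1}.

\begin{theorem}\label{main}
For a positive component $\Sigma$ of rank $d\geq12$ the following are equivalent.
\begin{enumerate}
\item $\Sigma$ is transitive.
\item $\Sigma$ is tame and complete.
\item A rational isometry identifies $\Sigma$ with some $\Sigma_{g,n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have seen that (3) implies (1) and that (1) implies (2).
Assume (2), and let $\sigma=(Z,a)$ be a connected cusp, with surface $F$.

\emph{Step 1: The flat surface.}
Give the spine of $F$ the lengths $\rho$.
In case (1) of Proposition~\ref{glue}, join its two faces by a cylinder.
In case (2), attach a cylinder to its one face, and fold the other end to a segment joining two poles.
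We obtain a surface $\varphi$ in some $\mc Q_{g,n}$.
Since the pairing of $Q(F)$ has rank $d-2$, in both cases $6g-6+2n=d$.

The span of the horizontal classes of $\varphi$ is the quotient of $\QQ^I$ in which the massless punctures vanish and the massive ones are equal.
The same holds for $\sigma$.
By Witt's theorem this identification extends to an isometry between $\Gamma_\QQ$ and the rational charge lattice of $\varphi$.
By Proposition~\ref{extreme}(a), we can choose the height and twist of the cylinder so that $\varphi$ has central charge $Z$.
Then $\varphi$ defines a connected cusp $\sigma'=(Z,a')$ of $\Sigma_{g,n}$.
By Lemma~\ref{flat}, Proposition~\ref{glue} and (S1), it has the same horizontal element as $\sigma$.

We are still free to compose the isometry with a transvection $v\mapsto v+s\langle\delta,v\rangle\delta$, $s\in\QQ$, and to adjust the twist accordingly.

\emph{Step 2: An extremal plane.}
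Let $\mu(\delta)=0$.
There is a unique functional $\hat\mu\in\mu+\RR\lambda$ whose minimum on the classes of $\sigma$ of least positive height is zero.
It depends continuously on $\mu$.
If $\mu$ is rational, then $\hat\mu$ is of the form $\sum h_ip(c_i)$, by Lemma~\ref{cut} and Proposition~\ref{extreme}(b).
By continuity, the conclusions of Proposition~\ref{extreme} hold for every $\hat\mu$.
That is, $\hat\mu$ is non-negative on $K(\sigma)$ and $K(\sigma')$, and has minimum zero on each of the sets $D_0$.

Choose $\mu$ so that its only rational zeros in $\Lambda$ are the multiples of $\delta$.
Then the rational zeros of $\hat\mu$ form a plane $L$.
It contains $\delta$, and classes of positive height of both $\sigma$ and $\sigma'$.

\emph{Step 3: The invariants on $L$.}
Since $\hat\mu\geq0$ on the classes in the upper half-plane, a class in $L$ of positive height can split only into classes in $L$.
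These are then proportional, so they cause no wall-crossing.
Multiples of $\delta$ are central in $\Lambda$, so their invariants do not change either.
Hence $a|_L$ is unchanged when we perturb $\rho$ to make $\sigma$ good.
By Lemma~\ref{cusp}(b) it is also constant on the segment from $\lambda$ to $\hat\mu$, except at the endpoint.

This endpoint exists, since $\hat\mu\geq0$ on $K$ implies $\hat\mu\in\HH_\rho$.
There the horizontal classes span $L$, and we have arrived from the side of $p(\delta)$, which is the outgoing one.
So $a|_L$ is given by the outgoing invariants of a Dynkin or Euclidean quiver.
By (S3) and Proposition~\ref{glue}, this quiver is $\tilde A_1$ in case (1) and $\tilde A_3$ in case (2), and its null root is $\delta$.

In the first case the seed is $S,T$ with $\langle S,T\rangle=2$ and $S+T=\delta$.
In the second it is $S,S,T,T$ with $\langle S,T\rangle=1$ and $2S+2T=\delta$.
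All weights vanish by positivity.
Such a seed is unique up to a transvection along $\delta$.
The same argument applies to $\sigma'$.
Using the freedom left in Step 1, we may therefore assume that $a=a'$ on $L$.

\emph{Step 4: Conclusion.}
Suppose that $a\neq a'$.
Since the horizontal elements agree, the set $D$ of kind (ii) is not empty.
By Step 2, $\hat\mu$ vanishes on an element of $D_0$.
This element lies in $L$, contradicting Step 3.
Hence $\sigma=\sigma'$, and the components $\Sigma$ and $\Sigma_{g,n}$ through this point coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2}]
By Lemma~\ref{cover}, $\mc S$ covers a positive component $\Sigma$.
Autoequivalences preserving $\mc S$ act on $\Sigma$ through $G$, so $\Sigma$ is transitive.
By Theorem~\ref{main} it is some $\Sigma_{g,n}$, which is also covered by $\mc Q_{g,n}$.
\end{proof}

\end{document}
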